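\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pen}{\operatorname{pen}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hj}{\hat\jmath}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}

\title{Regression adjustments in randomized experiments without sample splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider treatment effect estimators that fit and evaluate a flexible regression on the same units. Outside Gaussian designs, general-purpose theory permits this only for models of complexity $k=o(\sqrt n)$. We show that this barrier does not apply to least squares. If a model is chosen among $e^k$ arbitrary candidates by penalized least squares and has prediction risk of order $k/n$, then changing the treatment of $O(k)$ units produces an assignment that is exactly independent of the chosen model. General selection rules can require order $\sqrt{nk}$ changes. The result assumes regular noise, but nothing about the covariates, the candidates or the penalty. It follows that the bias from reusing the data is cubic in the regression error when that error is spread across units. Efficient inference then holds up to complexity $n^{2/3}$, i.e., at regression rates $o(n^{-1/6})$, and this threshold is sharp. For linear adjustments with symmetric covariates and Gaussian noise, consistency alone suffices.
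\end{abstract}

\section{Introduction}

Random assignment\footnote{\textbf{Significance Statement.} Analysts often search over many models on the data that they then use to estimate a treatment effect. We find that a search guided by goodness of fit uses up far less of the randomization than information-theoretic bounds suggest, and we determine how large such a search can be before ordinary confidence intervals fail.}
makes treatment independent of every prediction rule that is fixed in advance. Any such rule can therefore be subtracted from the outcomes without biasing the comparison of the two arms. In practice the rule is learned from the experiment itself, and the independence is lost. With a fixed number of covariates the resulting bias is asymptotically negligible \cite{freedman,lin}. The question is how far this extends to high-dimensional regression, specification search and machine learning.

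Wager et al.\ \cite{wager} give two answers. With Gaussian covariates and noise, every centered, risk-consistent linear adjustment is efficient, because Gaussian sample means are independent of the centered data. For other distributions they use cross-estimation, which evaluates each fit on held-out units. Sample splitting has since become the standard remedy \cite{dml}. It does not, however, describe an analysis that settles on one model after looking at all the data, and there is continuing interest in avoiding it in clinical trials \cite{vanlancker,zhao}.

For non-Gaussian data, the general guarantees without splitting stop at a common point. Bloniarz et al.\ \cite{bloniarz} require $s\log p=o(\sqrt n)$ for the lasso with $s$ active variables out of $p$. Empirical process arguments \cite{guo,vanlancker} bound the bias of a fit of complexity $k$ by $k/n$, and so require $k=o(\sqrt n)$. Chen et al.\ \cite{chen} require each unit to move its own prediction by $o(n^{-1/2})$, which is the same restriction for a fit with $k$ degrees of freedom. Results beyond this point use the form of a particular estimator, such as a linear projection \cite{newey}, or add an explicit correction \cite{jain,lei,zhao}. The closest in spirit is due to Bellec and Zhang \cite{bellec}. For Gaussian designs, they show that the de-biased lasso needs no degrees-of-freedom correction up to sparsity about $n^{2/3}$.

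In this paper, we show that the $\sqrt n$ barrier can be crossed by penalized least squares over an arbitrary class, with arbitrary covariates and no correction. Our main result is a finite-sample coupling: an accurate least squares fit of complexity $k$ is exactly independent of a copy of the design that differs from the real one in $O(k)$ units. The bias from reusing the data is thus no larger than if an adversary had reassigned $O(k)$ units. When the prediction errors on those units are of the typical size $\sqrt{k/n}$, the bias is $(k/n)^{3/2}$. The valid range grows from $k=o(n^{1/2})$ to $k=o(n^{2/3})$, and the required regression rate slows from $n^{-1/4}$ to $n^{-1/6}$. Unlike the design-based results of \cite{bloniarz,lei}, ours need the regression model to be approximately correct.

We first establish the coupling and an analogue for Bayesian posteriors. We then derive its consequences for inference, show that they cannot be improved in general, and identify symmetry as a condition that restores the full range of \cite{wager}.

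\section{Setting and notation}

We observe $n$ independent units $(X_i,W_i,Y_i)$ with $W_i\in\{0,1\}$ and $Y_i=Y_i(W_i)$. The covariates take values in any standard Borel space, and may be deterministic. The potential outcomes are
\[
Y_i(w)=\mu_w(X_i)+\eps_i(w),\qquad \E[\eps_i(w)\mid X_i]=0 .
\]
Given $X_i$, treatment is independent of the potential outcomes and has probability $\pi_i=\pi(X_i)\in[\eta,1-\eta]$, for a fixed $\eta>0$. Our main interest is the randomized experiment, where $\pi$ is constant.

A noise law is \emph{$\kappa$-regular}, for $\kappa\ge1$, if two conditions hold. First, it has mean zero, variance at most $\kappa$, and density at least $1/\kappa$ on $[-2,2]$; this interval merely fixes the units. Second, there is an auxiliary label $L$ such that $\law(\eps\mid L)$ is log-concave, with point masses allowed, and
\begin{equation}\label{eq:gap}
\Var\varphi(\eps)\le\kappa\,\E\Var\big(\varphi(\eps)\mid L\big)\quad\text{for all bounded }\varphi .
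\end{equation}
The second condition holds for log-concave densities, Student $t$ densities, and any density within a constant factor of one of these (Appendix~\ref{app:noise}). Unless stated otherwise, we assume that $\law(\eps_i(w)\mid X_i)$ is $\kappa$-regular for a fixed $\kappa$. It may be skewed, and may vary with $X_i$ and $w$.

In each arm, the adjustment $\hat f_w$ is obtained by minimizing
\[
Q_w(f)=\frac12\sum_{\{i:W_i=w\}}\big(Y_i-f(X_i)\big)^2+\pen(f)
\]
over a class of candidates. Neither the class nor the penalty need be convex. We study the augmented estimator \cite{rrz}, $\hat\tau=n^{-1}\sum_i\hat\Gamma_i$, where
\[
\hat\Gamma_i=\hat f_1(X_i)-\hat f_0(X_i)+\frac{W_i\big(Y_i-\hat f_1(X_i)\big)}{\hat\pi(X_i)}-\frac{(1-W_i)\big(Y_i-\hat f_0(X_i)\big)}{1-\hat\pi(X_i)} .
\]
In a randomized experiment we take $\hat\pi=n_1/n$, the treated fraction. This gives the estimator of \cite{wager} without cross-estimation. We write $\hat\tau^*=n^{-1}\sum_i\Gamma_i$ for the oracle version that uses $\mu_0$, $\mu_1$ and $\pi$. With i.i.d.\ units, $\hat\tau^*$ is efficient for $\tau=\E[Y(1)-Y(0)]$ \cite{hahn}.

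Finally, $\|g\|_n^2=n^{-1}\sum_i g(X_i)^2$, and $\|g\|_{[k]}$ is the average of the $k$ largest values of $|g(X_i)|$. For nonnegative vectors, $h^2(a,b)=\sum_j(\sqrt{a_j}-\sqrt{b_j})^2$, and similarly for densities. Recall that $h^2(a,b)\le\|a-b\|_1$, and that for probability vectors $h^2$ is at most the Kullback--Leibler divergence.

\section{How much randomization does a fit use up?}

Consider the treated arm and drop the subscript $w$. Let $Z_i=(X_i,W_i)$, and call $Z=(Z_1,\dots,Z_n)$ the design. Take any non-random candidates $f_1,\dots,f_M$ with any real penalties. Let $\hj$ be the smallest index minimizing $Q(f_j)$, and let $\hat f=f_{\hj}$. Write $\hat f^{(-i)}$ for the fit with unit $i$ deleted. The total prediction risk, in and out of sample, is
\[
R=\sum_{i=1}^n\E\Big[W_i\Big\{\big(\hat f-\mu\big)(X_i)^2+\big(\hat f^{(-i)}-\mu\big)(X_i)^2\Big\}\Big].
\]

\begin{theorem}\label{thm:coupling}
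On an extension of the probability space there is a design $Z'$ that has the same law as $Z$, is independent of $\hj$, and satisfies
\[
\E\,\#\{i:Z_i'\ne Z_i\}\le C\,\big(H(\hj)+R\big).
\]
Here $H(\hj)\le\log M$ is the Shannon entropy, and $C$ depends only on $\kappa$.
\end{theorem}

A search over $M=e^k$ candidates, one of which is close to $\mu$, typically has $R=O(k)$. The theorem then says that all but $O(k)$ units of the design look like fresh data to the fitted model. With fixed covariates, only treatment labels need to be changed.

For a general selection rule, Marton's inequality \cite{marton} gives a coupling with $O(\sqrt{nk})$ changes. That order is attained by reporting the sign of the treatment imbalance in each of $k$ blocks. The same square root appears in information-theoretic bounds on selection bias \cite{russo,xu}, and Theorem~\ref{thm:coupling} improves on them. With fixed covariates and any numbers $|a_{ij}|\le1$, it gives
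\[
\E\Big|\frac1n\sum_i(W_i-\pi_i)\,a_{i\hj}\Big|\le\frac1{2\sqrt n}+C\,\frac{k+R}{n}
\]
in place of a bound of order $\sqrt{k/n}$.

The proof rests on two observations. First, the event $\{\hj=j\}$ is a polyhedron in the responses, as in selective inference \cite{lee}. Its probability is therefore a log-concave function of any one noise variable, given the labels of the others. These probabilities also sum to one, which forces them to be nearly affine: their total departure from linearity is controlled by the information that $\hj$ carries about that variable. Mean-zero noise then has almost the same effect on the law of $\hj$ as no noise. Second, an observation with zero residual does not change a least squares fit. Together, these facts show that deleting a typical unit changes the law of $\hj$ by $O((k+R)/n)$ in total variation.

This is an on-average form of total variation stability \cite{bassily}. It concerns the law of the whole fit, whereas \cite{chen,kharel} concern the distance between predictions. Theorem~\ref{thm:coupling} also holds for canonical-link quasi-likelihoods, as noted after Lemma~\ref{lem:unit}.

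\subsection{Bayesian adjustments}

Posterior draws satisfy a similar bound with no entropy term and no regularity condition on the noise. Suppose the treated outcomes have conditional density $p_*(y\mid x)$ with respect to some measure. Take any working model $p_\theta(y\mid x)>0$ and any proper prior. Let $\theta$ be a posterior draw given the treated units, and $\theta^{(-i)}$ a draw with unit $i$ deleted.

\begin{proposition}\label{prop:bayes}
There is a design $Z'$ with the law of $Z$, independent of $\theta$, such that
\[
\E\,\#\{i:Z_i'\ne Z_i\}\le2\sum_i\E\Big[W_i\,h^2\big(p_{\theta^{(-i)}}(\cdot\mid X_i),\,p_*(\cdot\mid X_i)\big)\Big].
\]
\end{proposition}

\section{Inference without cross-estimation}

We now allow infinite classes and approximate minimizers. Let $1\le k\le n$ be an integer, and let $b,\Delta\ge0$. All three are non-random and may vary with $n$. The penalty is finite and nonnegative, and may depend on the covariates.

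\begin{theorem}\label{thm:main}
Suppose that $\hat\pi$ depends only on the design and, with probability tending to one, is bounded away from $0$ and $1$. For $w=0,1$, let $\G_w$ be a set of candidates that depends only on the covariates. Suppose that, with probability tending to one,
\begin{enumerate}
\item[(a)] every $f\in\G_w$ has $\|f-\mu_w\|_n^2\le k/n$ and $\|f-\mu_w\|_{[k]}\le b$;
\item[(b)] $\G_w$ is covered by at most $e^k$ balls of $\|\cdot\|_n$-radius $1/n$;
\item[(c)] $\hat f_w\in\G_w$ and $Q_w(\hat f_w)\le\inf_{\G_w}Q_w+\Delta$.
\end{enumerate}
Then, uniformly over all choices of $\hat f_0,\hat f_1$ satisfying (c),
\begin{equation}\label{eq:main}
\hat\tau-\hat\tau^*=O_P\bigg(\frac{kb}{n}+\frac{\sqrt k}{n}+\frac{1+\Delta}{\sqrt{nk}}+\sqrt{\frac kn}\,\|\hat\pi-\pi\|_n\bigg).
\end{equation}
In particular, in a randomized experiment, $\hat\tau-\hat\tau^*=o_P(n^{-1/2})$ whenever
\begin{equation}\label{eq:cond}
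k\to\infty,\qquad k=o(n),\qquad \Delta=o(\sqrt k),\qquad kb=o(\sqrt n).
\end{equation}
If also the units are i.i.d.\ and the $(\Gamma_i-\tau)^2$ are uniformly integrable, then $\hat\tau\pm z_{1-\alpha/2}(\hat V/n)^{1/2}$ has asymptotic coverage $1-\alpha$, where $\hat V$ is the sample variance of the $\hat\Gamma_i$.
\end{theorem}

The sets $\G_w$ are used only in the analysis. They may depend on the unknown $\mu_w$, and need only contain the fit with high probability. For a class with $d$ bounded parameters and polynomial Lipschitz constants, (b) holds with $k$ of order $d\log n$.

The term $kb/n$ in \eqref{eq:main} is the cost of reusing the data. One can always take $b=1$, by Cauchy--Schwarz, which recovers the classical condition $k=o(\sqrt n)$. Any further control on the largest errors improves on it. If they are of the same order as the root-mean-squared error $\delta=\sqrt{k/n}$, then $kb/n\asymp\delta^3$, and the last condition in \eqref{eq:cond} reads
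\[
k=o(n^{2/3}),\qquad\text{or equivalently}\qquad\delta=o(n^{-1/6}).
\]
For example, take a sieve estimator of an $a$-smooth function of $d$ variables that has the usual dimension and sup-norm rate, up to logarithms. It needs $a>d/4$, whereas the Donsker condition needs $a>d/2$.

The tolerance $\Delta$ has a direct meaning for specification search. An unblinded analyst may inspect all accurate specifications whose criterion is within $o(\sqrt k)$ of the best, and report the one with the most favorable treatment effect. Under \eqref{eq:cond}, the interval remains valid.

The theorem also applies to observational studies, where the last term of \eqref{eq:main} is the usual product of errors \cite{dml}. Binary and other $[0,1]$-valued outcomes can be handled by adding independent standard Gaussian noise to the outcomes in $Q_w$, while leaving them unchanged in $\hat\Gamma_i$ (Appendix~\ref{app:noise}).

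\subsection{Subset selection and the lasso}

Consider a randomized experiment with i.i.d.\ units and $X_i\in\mathbb R^p$. Call the covariates sub-Gaussian if $\|g(X)\|_{\psi_2}\le C_0\|g(X)\|_{L^2}$ for all affine $g$. This permits discrete, skewed and dependent coordinates.

\begin{corollary}\label{cor:sparse}
Suppose the covariates are sub-Gaussian, and each $\mu_w$ is affine with at most $s\ge1$ nonzero slopes. Let $\hat f_w$ minimize $Q_w$ over any set of affine functions. Suppose that, with probability tending to one, $\hat f_w$ has at most $C_0s$ nonzero slopes and $\|\hat f_w-\mu_w\|_{L^2}^2\le C_0s\log(np)/n$. Then $\hat\tau-\hat\tau^*=o_P(n^{-1/2})$ provided
\[
s\log(np)=o\big(n^{2/3}/\log^{1/3}n\big).
\]
\end{corollary}

The hypotheses on $\hat f_w$ are the standard conclusions of the theory for the lasso, subset selection and concave penalties \cite{brt,zhang}. No selection consistency or minimum signal strength is needed.

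\subsection{Sharpness}

The bias term in \eqref{eq:main} is attained by a simple subgroup search. Let $\pi=\hat\pi=1/2$, and let all outcomes be standard Gaussian, so that $\mu_0=\mu_1=0$. Fixed covariates mark $k$ disjoint subgroups of $m$ units each. Put $b=m^{-1/2}$. The treated candidates are the $2^k$ functions that equal $0$ or $b$ on each subgroup and vanish elsewhere. There is no penalty, and ties go to $b$. The only control candidate is $0$.

\begin{proposition}\label{prop:sharp}
In this example (a)--(c) hold with $\Delta=0$, and
\[
\E[\hat\tau-\hat\tau^*]\ge\frac{kb}{25n},\qquad\Var(\hat\tau-\hat\tau^*)\le\frac{k}{n^2}.
\]
Moreover $H(\hj)+R\le3k$, and every coupling as in Theorem~\ref{thm:coupling} changes at least $k/50$ units on average.
\end{proposition}

Coverage thus tends to zero when $kb/\sqrt n\to\infty$. With $m=\lfloor n/k\rfloor$ and $n^{2/3}\ll k\ll n$, inference fails even though the model is correct and the fit is uniformly consistent at rate $\sqrt{k/n}$. With $m=1$, it fails as soon as $k\gg\sqrt n$, so control of the largest errors is also needed.

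\subsection{Symmetric designs}

The cubic term is absent in the Gaussian setting of \cite{wager}. For penalized least squares, central symmetry of the covariates is enough to remove it.

\begin{theorem}\label{thm:sym}
Consider a randomized experiment with i.i.d.\ units and $Y(w)=c_w+X\cdot\beta_w+\eps(w)$. Suppose that $\eps(w)\sim N(0,\sigma_w^2)$ is independent of $X$, with $\sigma_w>0$ fixed, and that $X-x_0$ and $x_0-X$ have the same law for some $x_0$. Let $(\hat c_w,\hat\beta_w)$ be a minimizer of $Q_w$ computed from arm $w$, with a free intercept and any non-random penalty $\pen(\beta)\in[0,\infty]$. If
\[
\frac1n\sum_{i=1}^n\big((X_i-x_0)\cdot(\hat\beta_w-\beta_w)\big)^2\to_p0\quad\text{for }w=0,1,
\]
then $\hat\tau-\hat\tau^*=o_P(n^{-1/2})$.
\end{theorem}

No rate, entropy bound or tail condition on $X$ is required. The theorem covers elliptical designs, and linear transformations of random signs such as those in the simulations of \cite{wager}.

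\section{Discussion}

A fitted model with $k$ bits of complexity could in principle encode $k$ bits about the treatment imbalance. Our results show that an accurate least squares fit cannot use its bits to track that imbalance across many units. The analyst need not be blinded for this to hold. It is enough that the search is decided, up to a tolerance, by penalized goodness of fit.

Cross-estimation remains the safer choice when the model is badly misspecified, when a greedy algorithm stops far from the optimum, or when $kb$ exceeds $\sqrt n$. We also assume independent assignments and a penalty that does not depend on the outcomes. We do not know whether Theorem~\ref{thm:coupling} holds for discrete outcomes without added noise.

\appendix
\section{Proofs}

Below, $C$ denotes a constant that may change between lines. In the first subsection it depends only on $\kappa$. We take all selections and suprema to be measurable.

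\subsection{Proof of Theorem \ref{thm:coupling}}

We use Pr\'ekopa's theorem \cite{prekopa} in the following form. If $\xi$ is a random vector with independent log-concave coordinates and $B$ is a convex Borel set, then $t\mapsto\PP[(\xi,t)\in B]$ is log-concave.

\begin{lemma}\label{lem:affine}
Let $q(t)=(q_j(t))_j$ be a probability vector for each $t\in\mathbb R$, with every $q_j$ log-concave. Let $U$ have mean zero and variance at most $\kappa$, with $\PP[U\ge\frac12]$ and $\PP[U\le-\frac12]$ both at least $c=1/(8\kappa)$. Then, for every nonnegative vector $v$,
\[
\|\E q(U)-q(0)\|_1\le C\,\E h^2\big(q(U),v\big).
\]
\end{lemma}

\begin{proof}
The left side equals $2\sum_j(\E q_j(U)-q_j(0))_+$. It therefore suffices to show, for a bounded log-concave $\varphi$ and a scalar $v\ge0$, that
\[
\E\varphi(U)-\varphi(0)\le C\,V(v),\qquad V(v)=\E\big(\sqrt{\varphi(U)}-\sqrt v\big)^2 .
\]
Put $a=\varphi(0)$, and assume $\E\varphi(U)>a$. By log-concavity, $\varphi\le a$ on at least one side of $0$. If $v>a$, this gives $V(v)\ge c(\sqrt v-\sqrt a)^2$. If $v\le a$, then $\sqrt a\le(\E\varphi(U))^{1/2}\le\sqrt v+V(v)^{1/2}$. In both cases $V(a)\le CV(v)$, so we may take $v=a$. The case $a=0$ is then trivial. Otherwise, rescale so that $a=1$, and write $V=V(1)$.

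If $V\ge c/4$, then $\E\varphi(U)-1\le2\sqrt V+V\le CV$. If $V<c/4$, then $\varphi$ is positive somewhere on each side of $0$. Hence $\varphi(u)\le e^{\beta u}$ for some real $\beta$ and all $u$. The side where $\beta u\le0$ yields $c(1-e^{-|\beta|/4})^2\le V<c/4$, so $\beta^2\le64V/c$. Finally,
\[
\varphi(u)-1\le\beta u+2\beta^2u^2+2\big(\sqrt{\varphi(u)}-1\big)^2 .
\]
For $|\beta u|\le1$ this follows from $e^x\le1+x+x^2$. For $|\beta u|>1$ it follows from $\varphi\le2+2(\sqrt\varphi-1)^2$ and $x+2x^2\ge1$ for $|x|\ge 1$. Taking expectations and using $\E U=0$ completes the proof.
\end{proof}

The next lemma compares the law of the fit with and without one unit.

\begin{lemma}\label{lem:unit}
Let $A_1,\dots,A_M$ be affine functions of a vector with independent log-concave coordinates, and let $g_1,\dots,g_M$ be real numbers. Let $q(t)$ and $p(t)$ be the laws of the smallest maximizer over $j$ of
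\[
A_j-\tfrac12(t-g_j)^2\qquad\text{and}\qquad A_j+tg_j,
\]
respectively. Let $\eps$ be $\kappa$-regular, and put $\bar q=\E q(\eps)$ and $J=\E h^2(q(\eps),\bar q)$. Then
\[
\|\bar q-p(0)\|_1\le C\Big(J+\sum_j\big(\bar q_j+p_j(0)\big)g_j^2\Big).
\]
\end{lemma}

\begin{proof}
Each selection event is an intersection of half-spaces in the underlying vector and $t$. Thus every $q_j$ and $p_j$ is log-concave. Also,
\[
A_l-\tfrac12(t+g_j-g_l)^2=(A_l+tg_l)-\tfrac12(g_l-g_j)^2-\big(tg_j+\tfrac12t^2\big).
\]
If $j$ is the smallest maximizer of $A_l+tg_l$, it is therefore also the smallest maximizer of the left side. Hence
\begin{equation}\label{eq:dom}
p_j(t)\le u_j(t):=q_j(t+g_j).
\end{equation}
Write $D=\sum_j\bar q_jg_j^2$.

\emph{Step 1: all $|g_j|\le1$.} Let $T$ have the density $\rho(t)=(1-|t|)_+$. Regularity gives $\int_{-2}^2h^2(q(t),\bar q)\,dt\le\kappa J$. Both $\rho$ and $\rho(\cdot-g_j)$ are bounded by $1$ and supported in $[-2,2]$, so
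\begin{equation}\label{eq:hell}
\E h^2(q(T),\bar q)\le\kappa J,\qquad\E h^2(u(T),\bar q)\le\kappa J .
\end{equation}
Since $\rho$ is $1$-Lipschitz and its translates have equal integrals,
\begin{align*}
\|\E u(T)-\E q(T)\|_1&=\sum_j\Big|\int\big(q_j(t)-\bar q_j\big)\big(\rho(t-g_j)-\rho(t)\big)\,dt\Big|\\
&\le\sum_j\int_{-2}^2|g_j|\,|q_j(t)-\bar q_j|\,dt\ \le\ 2\kappa J+4D=:\gamma .
\end{align*}
The last step uses $|g|\,|x-y|\le2(\sqrt x-\sqrt y)^2+yg^2$ for $|g|\le1$. By \eqref{eq:dom}, and because $p(t)$ and $q(t)$ each sum to one,
\[
\E\|u(T)-p(T)\|_1=\sum_j\E u_j(T)-1\le\gamma .
\]
With \eqref{eq:hell}, this gives $\E h^2(p(T),\bar q)\le2\gamma+2\kappa J$. Now consider the sequence
\[
\bar q,\quad q(0),\quad \E q(T),\quad \E u(T),\quad \E p(T),\quad p(0).
\]
The third and fourth of its five steps have $\ell_1$-length at most $\gamma$. The other three have length at most $C(J+D)$, by Lemma~\ref{lem:affine} with $v=\bar q$ applied to $(q,\eps)$, $(q,T)$ and $(p,T)$. Thus $\|\bar q-p(0)\|_1\le C(J+D)$.

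\emph{Step 2: general $g_j$.} Let $G=\{j:|g_j|\le1\}$. If $G$ is empty, the claim is trivial. Otherwise, use a superscript $G$ for the quantities obtained by maximizing over $G$ only. The restricted and unrestricted maximizers agree whenever the latter lies in $G$. Hence
\[
\E\|q(\eps)-q^G(\eps)\|_1\le2D,\qquad\|p(0)-p^G(0)\|_1\le2\sum_jp_j(0)g_j^2 .
\]
It follows that $\|\bar q-\bar q^G\|_1\le2D$, $J^G\le3J+12D$ and $D^G\le3D$. Step 1, applied to the restricted problem, finishes the proof.
\end{proof}

The same proof covers a loss $\psi(\theta_j)-y\theta_j$ with $\psi$ convex and differentiable, where $y=\mu+t$. Set $g_j=\psi'(\theta_j)-\mu$, and define $p(t)$ through $A_j+t\theta_j$. The selection events are still convex. Inequality \eqref{eq:dom} holds because $\theta\mapsto\psi'(\theta_j)\theta-\psi(\theta)$ is maximized at $\theta_j$.

The last ingredient is the sequential coupling of Marton \cite{marton}.

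\begin{lemma}\label{lem:couple}
Let $Z_1,\dots,Z_n$ be independent, and let $\Theta$ be any random element. Let $\F_i$ be a $\sigma$-field that contains $\sigma(Z_{<i})$ and is independent of $Z_i$, and let $\nu_i$ be an $\F_i$-measurable law. Then there is a $Z'$ with the law of $Z$, independent of $\Theta$, such that
\[
\E\,\#\{i:Z_i'\ne Z_i\}\le\sum_i\E\big\|\law(\Theta\mid Z_i,\F_i)-\nu_i\big\|_1 .
\]
\end{lemma}

\begin{proof}
Using fresh randomness, draw $Z_i'$ given $(\Theta,Z_{\le i})$ according to a maximal coupling of $\law(Z_i\mid\Theta,Z_{<i})$ with $\law(Z_i)$. Then $Z_i'$ has the law of $Z_i$ and is independent of $(\Theta,Z_{<i},Z'_{<i})$. This gives the stated law and independence of $Z'$. Moreover,
\begin{align*}
2\,\PP[Z_i'\ne Z_i]&=\E\|\law(Z_i\mid\Theta,Z_{<i})-\law(Z_i)\|_1\\
&\le\E\|\law(Z_i\mid\Theta,\F_i)-\law(Z_i)\|_1\\
&=\E\|\law(\Theta\mid Z_i,\F_i)-\law(\Theta\mid\F_i)\|_1 .
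\end{align*}
The inequality is Jensen's. The last two expressions both equal the mean distance between the joint law of $(Z_i,\Theta)$ and the product of its marginals, given $\F_i$. By the triangle and Jensen inequalities, the last one is at most $2\,\E\|\law(\Theta\mid Z_i,\F_i)-\nu_i\|_1$.
\end{proof}

We now prove the theorem. Generate each $\eps_i=\eps_i(1)$ together with its label $L_i$, independently across units. Let $\F_i=\sigma(Z_l,L_l:l\ne i)$. Given $\F_i$, the variables $(\eps_l)_{l\neq i}$ are independent and log-concave, and they are independent of unit $i$. Put $g_{jl}=(f_j-\mu)(X_l)$ and
\[
A_j=-\pen(f_j)+\sum_{l\ne i}W_l\big(\eps_lg_{jl}-\tfrac12g_{jl}^2\big).
\]
Condition on $(Z_i,\F_i)$, and apply Lemma~\ref{lem:unit} with $g_j=g_{ji}$ and $\eps=\eps_i$. The vector $\nu_i=p(0)$ is the conditional law of the index of $\hat f^{(-i)}$, and is $\F_i$-measurable. The conditional law of $\hj$ is $\nu_i$ if $W_i=0$, and $\bar q$ if $W_i=1$. Writing $J_i$ for the corresponding $J$, Lemmas~\ref{lem:unit} and~\ref{lem:couple} give
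\[
\E\,\#\{i:Z_i'\ne Z_i\}\le C\Big(\sum_i\E[W_iJ_i]+R\Big).
\]

Still conditionally on $(Z_i,\F_i)$, we have $\sqrt{\bar q_j}\ge\E\sqrt{q_j(\eps_i)}$. Together with \eqref{eq:gap}, this yields
\begin{align*}
J_i\le2\sum_j\Var\sqrt{q_j(\eps_i)}&\le2\kappa\sum_j\E\Var\Big(\sqrt{q_j(\eps_i)}\,\Big|\,L_i\Big)\\
&\le2\kappa\,\E h^2\big(q(\eps_i),\,\E[q(\eps_i)\mid L_i]\big).
\end{align*}
When $W_i=1$, the two vectors in the last line are $\law(\hj\mid Z,L,\eps_i)$ and $\law(\hj\mid Z,L)$. Bounding $h^2$ by the Kullback--Leibler divergence gives $\E[W_iJ_i]\le2\kappa\,I(\eps_i;\hj\mid Z,L)$, where $I$ is mutual information. The $\eps_i$ are independent given $(Z,L)$, so
\[
\sum_iI(\eps_i;\hj\mid Z,L)\le I(\eps_1,\dots,\eps_n;\hj\mid Z,L)\le H(\hj).
\]
This proves the theorem. \qed

\subsection{Proof of Proposition \ref{prop:bayes}}

Let $\F_i$ be generated by the data of all units except $i$, and let $\nu_i$ be the posterior given these data. If $W_i=0$, then $\law(\theta\mid Z_i,\F_i)=\nu_i$. If $W_i=1$, suppress $X_i$ and put $\bar p=\int p_\theta\,d\nu_i$. The density of $\law(\theta\mid Z_i,\F_i)$ with respect to $\nu_i$ is
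\[
\int\frac{p_*p_\theta}{\bar p}\ \ge\ \Big(\int\sqrt{p_*p_\theta}\Big)^2\ \ge\ 1-h^2(p_\theta,p_*),
\]
by Cauchy--Schwarz and $\int\bar p=1$. The $\ell_1$ distance to $\nu_i$ is thus at most $2\int h^2(p_\theta,p_*)\,d\nu_i$. Now apply Lemma~\ref{lem:couple}. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Condition on covariates for which (a) and (b) hold. All bounds below are uniform over such covariates. We treat arm $1$; arm $0$ is symmetric. For a candidate $f$, write $g_i=(f-\mu)(X_i)$ and
\[
S(f)=\sum_i(W_i/\pi_i-1)\,g_i .
\]
This arm contributes to $\hat\tau-\hat\tau^*$ the amount
\[
-\frac{S(\hat f)}n+\frac1n\sum_iW_i\Big(\frac1{\hat\pi(X_i)}-\frac1{\pi_i}\Big)(\eps_i-\hat g_i).
\]
Given the design, the part involving $\eps_i$ has mean zero and variance at most $C\|\hat\pi-\pi\|_n^2/n$. The part involving $\hat g_i$ is at most $C\sqrt{k/n}\,\|\hat\pi-\pi\|_n$ in absolute value. It remains to bound $S(\hat f)$.

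\emph{Step 1: reduction to exact minimizers.} Partition $\G$ into at most $e^k$ cells of diameter at most $2/n$. From each cell choose a function whose penalty is within $1$ of the infimum over that cell. Call the resulting set $\mathcal N$. For $\lambda=\pm\sqrt{k/n}$, let $f_\lambda$ be the first minimizer of $Q-\lambda S$ over $\mathcal N$.

Replacing $f\in\G$ by its representative increases $Q-\lambda S$ by at most
\[
r=1+2\Big\{\Big(\frac1n\sum_iW_i\eps_i^2\Big)^{1/2}+\sqrt{k/n}+|\lambda|/\eta\Big\}=O_P(1).
\]
So every $\hat f$ satisfying (c) obeys
\[
Q(f_\lambda)-\lambda S(f_\lambda)\le Q(\hat f)-\lambda S(\hat f)+r\le Q(f_\lambda)+\Delta-\lambda S(\hat f)+r .
\]
Using both signs of $\lambda$, we obtain
\begin{equation}\label{eq:tilt}
|S(\hat f)|\le\max_\lambda|S(f_\lambda)|+(\Delta+r)\sqrt{n/k}.
\end{equation}

\emph{Step 2: coupling.} Up to a term free of $f$,
\[
Q(f)-\lambda S(f)=\frac12\sum_iW_i\Big(Y_i-f(X_i)+\frac\lambda{\pi_i}\Big)^2+\pen(f)+\lambda\sum_ig_i .
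\]
This is a penalized least squares criterion with non-random penalties and candidates $f-\lambda/\pi$, $f\in\mathcal N$. By (a), each candidate has total squared error at most $(1+1/\eta)^2k$ over the $n$ units. The fit with unit $i$ deleted is independent of $W_i$, and equals the full fit when $W_i=0$. The leave-one-out part of $R$ is therefore at most $1/\eta$ times the expected total squared error of the full fit. Hence $R\le Ck$.

Theorem~\ref{thm:coupling} now provides an assignment $W'$, independent of $f_\lambda$, that differs from $W$ in $N$ units with $\E N\le Ck$. Let $g_i$ denote the errors of $f_\lambda$. Then
\[
S(f_\lambda)=\sum_i(W_i'/\pi_i-1)\,g_i+\sum_i(W_i-W_i')\,g_i/\pi_i .
\]
By independence, the first sum has second moment at most $k/\eta$. By (a), the second is at most $b\max(N,k)/\eta$ in absolute value. Thus $\E|S(f_\lambda)|\le C(\sqrt k+kb)$. With \eqref{eq:tilt}, this proves \eqref{eq:main}.

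\emph{Step 3: inference.} In a randomized experiment $\|\hat\pi-\pi\|_n=O_P(n^{-1/2})$, so \eqref{eq:cond} makes \eqref{eq:main} $o_P(n^{-1/2})$. Arm $1$ contributes $(1-W_i/\hat\pi)\hat g_i+W_i(1/\hat\pi-1/\pi)\eps_i$ to $\hat\Gamma_i-\Gamma_i$. Hence $n^{-1}\sum_i(\hat\Gamma_i-\Gamma_i)^2\to_p0$. Regularity bounds $\Var\Gamma_i$ away from zero. Coverage follows from the law of large numbers and the Lindeberg central limit theorem for the $\Gamma_i$. \qed

\subsection{Proof of Corollary \ref{cor:sparse}}

Put $k_0=s\log(np)$ and $k=\lceil C_1k_0\rceil$, for a large constant $C_1$. Let $\G_w$ consist of the candidates that satisfy the assumed sparsity and $L^2$ bounds. Then (c) holds with $\Delta=0$.

For a fixed $d$-dimensional space of affine functions and a fixed set $I$ of $m$ units, \cite[Theorem 5.39]{vershynin} gives
\[
\sum_{i\in I}g(X_i)^2\le C(m+d+t)\,\|g\|_{L^2}^2\quad\text{for all $g$ in the space},
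\]
with probability at least $1-2e^{-t}$. Take a union bound over supports of size at most $(C_0+1)s$, and over the at most $(en/m)^m$ sets $I$, for $m\in\{k,n\}$. With probability tending to one, all such $g$ and $I$ satisfy
\[
\sum_{i\in I}g(X_i)^2\le C\big(k_0+m\log(en/m)\big)\|g\|_{L^2}^2 .
\]
The case $m=n$ gives $\|f-\mu_w\|_n^2\le k/n$ on $\G_w$, if $C_1$ is large. The case $m=k$ gives the rest of (a), with $b=C\sqrt{k\log n/n}$.

For each support, the candidates in $\G_w$ lie in a $\|\cdot\|_n$-ball of radius $1$ in dimension at most $C_0s+1$. They are covered by $(3n)^{C_0s+1}$ balls of radius $1/n$. Summing over supports gives (b). Finally, $kb=O(k^{3/2}\sqrt{\log n/n})=o(\sqrt n)$, so \eqref{eq:cond} holds. \qed

\subsection{Proof of Proposition \ref{prop:sharp}}

The claims about (a)--(c) and $H(\hj)+R$ follow from $mb^2=1$. We have $\hat\tau-\hat\tau^*=-S(\hat f)/n$, and $S(\hat f)$ is a sum of $k$ independent copies of $b(2N-m)B$. Here $N\sim\mathrm{Bin}(m,\frac12)$ counts the treated units in a subgroup, and $B$ indicates that the value $b$ is selected there. Each copy has second moment at most $1$, which gives the variance bound.

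For $N\ge1$ we have $\PP[B=1\mid N]=\Phi(-\frac12\sqrt{N/m})$, and for $N=0$ this probability is $1$. With $\phi=\Phi'$, it decreases by at least $\phi(\frac12)/(4m)$ each time $N$ increases by one. Since $\Var N=m/4$, we get $\operatorname{Cov}(N,B)\le-\phi(\frac12)/16$. Therefore
\[
\E S(\hat f)\le-kb\,\phi(\tfrac12)/8\le-kb/25 .
\]
For any coupling as in Theorem~\ref{thm:coupling}, $\E S(\hat f)=2\,\E\sum_i(W_i-W_i')\hat f(X_i)$. As $|\hat f|\le b$, the last claim follows. \qed

\subsection{Proof of Theorem \ref{thm:sym}}

Condition on the assignments, with $n_1/n$ bounded away from $0$ and $1$, and treat arm $1$. Take $x_0=0$ and $\sigma_1=1$ without loss of generality. Write $\hat u=\hat\beta_1-\beta_1$ and $\hat c=\hat c_1-c_1$. Choose $\delta\to0$ so that, with probability tending to one, $\hat u$ lies in
\[
B=\Big\{u:\sum_{i=1}^n(X_i\cdot u)^2\le n\delta^2\Big\}.
\]
Put $T(u)=\sum_iW_iX_i\cdot u$ and $F_\eps(u)=\frac12\sum_iW_i(\eps_i-X_i\cdot u)^2+\pen(\beta_1+u)$. At intercept error $c$, the criterion is $F_{\eps-c}$. This equals $F_\eps+cT$ up to a term free of $u$.

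Let $u_c$ minimize $F_{\eps-c}$ over $B$ to within $\delta$, by a rule that depends only on this function and on $B$. Changing the sign of any pair $(X_i,\eps_i)$ preserves $F_\eps$, $B$ and the law of the data. Hoeffding's inequality thus gives $\PP[|T(u_0)|>t\delta\sqrt n]\le2e^{-t^2/2}$. The likelihood ratio for shifting the treated noise by $c$ has second moment at most $e^{nc^2}$. By Cauchy--Schwarz,
\[
\PP\big[|T(u_c)|>t\delta\sqrt n\big]\le\sqrt2\,e^{nc^2/2-t^2/4}.
\]
Apply this with $c=\pm2^j/\sqrt n$ and $t=2^{j+1}$, for all $j\ge j_0\ge1$. The total failure probability is at most $3\sum_{j\ge j_0}e^{-4^j/2}$, which is small when $j_0$ is large.

Suppose that none of these bounds fails and that $\hat u\in B$. Take the least $j\ge j_0$ with $2^j\ge2\sqrt n|\hat c|$. Since $\hat u$ minimizes $F_\eps+\hat cT$, adding the optimality inequalities for $\hat u$ and $u_c$ gives
\[
(c-\hat c)\big(T(u_c)-T(\hat u)\big)\le\delta .
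\]
For $c=\pm2^j/\sqrt n$, the difference $c-\hat c$ has the sign of $c$ and magnitude at least $1/\sqrt n$. Hence
\[
|T(\hat u)|\le(2^{j+1}+1)\,\delta\sqrt n\le3\delta\sqrt n\,\big(2^{j_0}+4\sqrt n|\hat c|\big).
\]
The free intercept satisfies $\hat c=n_1^{-1}\{\sum_iW_i\eps_i-T(\hat u)\}$. Substituting this, and using $\delta\to0$, gives $T(\hat u)=O_P(\delta\sqrt n)$.

The control covariates are symmetric and independent of $\hat u$, so also $\sum_i(1-W_i)X_i\cdot\hat u=O_P(\delta\sqrt n)$. Replacing $\mu_1$ by $\hat f_1$ thus changes the estimator by $n^{-1}\sum_iX_i\cdot\hat u-T(\hat u)/n_1=o_P(n^{-1/2})$. Replacing $\pi$ by $n_1/n$ in the oracle changes it by $O_P(1/n)$. \qed

\section{Examples of regular noise}\label{app:noise}

A log-concave law satisfies \eqref{eq:gap} with a constant label.

Suppose a density $p_0$ satisfies \eqref{eq:gap} with constant $\kappa_0$, and $p_0/a\le p\le ap_0$. With probability $1/a$, draw $\eps$ and its label from $p_0$. Otherwise, draw $\eps$ from the normalized remainder $p-p_0/a$, and let the label reveal it. The label also records which case occurred. Then $p$ satisfies \eqref{eq:gap} with constant $a^2\kappa_0$.

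The $t$ density with $\nu>2$ degrees of freedom is within a constant factor of the mixture in which $\PP[L=j]=w_j\propto2^{-\nu j}$ for $j\ge0$, and $\eps$ is uniform on $[-2^j,2^j]$ given $L=j$. Let $m_j$ and $s_j$ be the conditional mean and standard deviation of $\varphi(\eps)$. Each interval is half of the next, so $|m_j-m_{j-1}|\le\sqrt2s_j$. Young's convolution inequality gives $\sum_jw_j(m_j-m_0)^2\le C\sum_jw_js_j^2$, which implies \eqref{eq:gap}.

Finally, a $[0,1]$-valued variable plus an independent standard Gaussian has a log-density with second derivative at most $-1+\frac14$. After centering, it is regular with an absolute constant. Regularity enters the proof of \eqref{eq:main} only through the outcomes in $Q_w$; those in $\hat\Gamma_i$ need only have bounded variance. So \eqref{eq:main} holds when the added noise is used for fitting alone. The coverage statement holds as well, provided $\Var\Gamma_i$ is bounded away from zero.

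\end{document}
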